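\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\core}{\operatorname{core}}
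\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Counting bare curves in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ekholm and Shende perturbed the Cauchy--Riemann equation on a Calabi--Yau threefold with a Maslov zero Lagrangian so that the solutions without ghost components can be counted by themselves. We construct such perturbations for every closed Lagrangian in every closed symplectic manifold of dimension $2n\ge 6$, in all degrees and Euler characteristics at once. Bare solutions degenerate in codimension at least two in the interior, and at least one on the boundary. In particular, the bare solutions of each type of index zero are embedded and finite in number.

Ghost bubbling has codimension at least two if $n=3$ or if there is no Lagrangian. This range is sharp: for every $n\ge4$, boundary ghosts form in codimension one in $(\C\P^n,\R\P^n)$.
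\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gromov--Witten invariants receive contributions from stable maps that collapse some components of their domain. In the terminology of Ekholm and Shende \cite{ES}, a collapsed component is a \emph{ghost}, and a map without ghosts is \emph{bare}. To count the bare maps by themselves, one needs to know that they rarely converge to maps with ghosts. Statements of this kind are called ghost bubble censorship.

Such statements were obtained by Ionel and Zinger in genus one \cite{Ionel,Zinger}, by Niu in genus two \cite{Niu}, and in all genera by Doan and Walpuski \cite{DW} and by Ekholm and Shende \cite{SOB,ghost}. The results in all genera say that the nonconstant part of a limit is singular where a ghost is attached. In real dimension six this is enough, because the index does not depend on the genus. In dimension $2n>6$, deleting a ghost of genus $h$ raises the index by $2(n-3)h$, and a singularity of bounded codimension no longer gives a contradiction.

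Multiple covers are a second obstacle. They have to be removed by a perturbation, and censorship has to survive it. The main theorem of \cite{ES} achieves this when $X$ is a Calabi--Yau 3-fold and $L\subset X$ is a Lagrangian of Maslov index zero, for a fixed degree and a fixed lower bound on the Euler characteristic. Parker expects the resulting theory to extend beyond the Calabi--Yau and Maslov zero conditions \cite{Parker}. For closed curves, Xu \cite{Xu} has defined reduced virtual classes in all genera and dimensions, by abstract perturbations of a Kuranishi atlas; there are also algebraic constructions, see \cite{CMMP}. Xu's method is designed to avoid censorship, and he leaves open whether it applies to curves with boundary.

In this article we prove censorship for suitably perturbed maps, with no condition on the pair $(X,L)$ other than compactness and $n\ge3$. To state the result we fix some terms. A stable map $u\colon (S,\partial S)\to(X,L)$ has \emph{type} $(d,\chi)$ if it represents $d\in H_2(X,L)$ and a smoothing of $S$ has Euler characteristic $\chi$. The domain may be disconnected, but $u$ is not constant on any connected component. The index is
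\[
\ind=\ind(d,\chi)=(n-3)\chi+\mu(d),
\]
where $\mu$ is the Maslov class. We write $\tilde u\colon\tilde S\to X$ for the normalization of the nonconstant components. A \emph{cluster} of $u$ is a connected component of the union of its nodes and ghost components. It is a \emph{boundary} cluster if it contains a boundary point or an elliptic node, and an \emph{interior} cluster otherwise.

Following \cite{ES}, a map is \emph{0-generic} if it embeds a smooth curve, with interior disjoint from $L$. A 1-parameter family is \emph{1-generic} if its members are 0-generic with finitely many exceptions, each of which is either a transverse crossing (one boundary double point, or one interior point on $L$) or is obtained from such a crossing by declaring it a boundary node. A set of maps has \emph{dimension at most $k$} if it is covered by countably many smooth families of dimension at most $k$. We use tame almost complex structures that are \emph{standard near $L$}, meaning that $L$ is covered by holomorphic charts in which it is $\R^n\subset\C^n$. These always exist; see Section \ref{ssec:J}.

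\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n\ge6$, let $L\subset X$ be a closed, possibly empty, Lagrangian submanifold, and let $J$ be standard near $L$. There are a neighborhood $N$ of $L$ and a weighted multi-section $\lambda$, defined on stable maps of all types, which vanishes on ghost components and at all points mapping to $N$, such that the solutions of $\dbar_Ju=\lambda(u)$ of each type form a compact space with the following properties.
\begin{enumerate}
\item The solutions with smooth domain are transversely cut out, of dimension $\ind$. Each is injective outside a finite set.
\item Let $u$ range over those limits of bare solutions which have $a$ interior and $b$ boundary clusters. The maps $\tilde u$ form a set of dimension at most
\[
\ind-2a-b .
\]
If $n=3$, those for which $u$ has a ghost form a set of dimension at most $\ind-2$.
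\item A stable map $u$ whose nodes all map to $L$ is a solution if and only if $\tilde u$ is.
\item If $\ind=0$, the bare solutions are finite in number and 0-generic.
\end{enumerate}

Moreover, given $d$ and $\chi_{\min}$, any two pairs $(J,\lambda)$ obtained from our construction are joined by a 1-parameter family for which the vanishing properties, compactness, and $(1)$--$(3)$ hold for $\chi\ge\chi_{\min}$, with $\ind+1$ in place of $\ind$. If $\ind=0$, and either $n=3$ or $L=\emptyset$, then its bare solutions form a compact, transversely cut out, 1-generic family. For $n=3$, a bare curve is then a solution if and only if its normalization is.
\end{theorem}

Theorem \ref{thm:main} is proved in Section \ref{sec:main}. When $n=3$ and $\mu=0$, it gives the properties listed in \cite[Theorem 1.1]{ES}. For closed curves it yields invariants which count embedded curves.

\begin{corollary}\label{cor:closed}
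Let $L=\emptyset$. Let $A$ be a closed oriented manifold and $\alpha\colon A\to X^k$ a generic smooth map, where $k\ge0$ and $\ind(d,2-2g)+2k+\dim A=2nk$. There are finitely many connected smooth solutions of genus $g$ and class $d$ with $k$ points constrained by $\alpha$, and they are embedded. Their weighted signed count depends only on $g$, $d$, the homotopy class of $\alpha$, and the deformation class of $\omega$.
\end{corollary}

The estimate in Theorem \ref{thm:main}(2) allows boundary ghosts to form in codimension one when $n\ge4$. It is natural to hope that they do not, so that the 1-parameter theory would look the same in every dimension. This is false.

\begin{theorem}\label{thm:wall}
Let $n\ge4$, and let $N$ be a neighborhood of $L=\R\P^n$ in $X=\C\P^n$. There is a type $(d,\chi)$ such that the following holds for every $J$ which equals the standard structure on $N$ and is sufficiently $C^1$-close to it. As $u$ ranges over the maps with a ghost which are limits of $J$-holomorphic maps of type $(d,\chi)$ with smooth domain, the maps $\tilde u$ form a set of dimension at least $\ind-1$.

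The same holds for the solutions of $\dbar_Ju=\lambda(u)$, for some pairs $(J,\lambda)$ as in Theorem \ref{thm:main}.
\end{theorem}

\begin{remark}
Our sections are smooth along each stratum of the space of stable maps, and are continuous across strata on a compact set containing all solutions. We do not claim that they are sc-smooth across strata, as those of \cite{ES} are. Transversality at a nodal curve is meant within its stratum, and Lemma \ref{lem:ends} gives the corresponding gluing statement. We do not revisit the orientations and skein relations of \cite{SOB,Parker}, and we do not compare the numbers of Corollary \ref{cor:closed} with those of \cite{ES,Xu}. The examples for Theorem \ref{thm:wall} have positive index.
\end{remark}

\section{Outline of the construction}

This section is informal and is not used in the proofs.

\subsection{Perturbing one sheet at a time}
Over a small ball around a general point of its image, any holomorphic map consists of finitely many discs. We number these discs in all possible ways, and change $J$ on each disc according to its number. This combines the multi-valued perturbations of \cite{FO} with domain dependent almost complex structures, as used in \cite{CM}. Constant components are not perturbed, and every solution is locally holomorphic for some almost complex structure. The cut-off functions are chosen on a quotient of the space of maps which forgets the moduli of the ghosts.

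\subsection{Making the equation integrable at the nodes}
We also change $J$ so that it becomes integrable near the image of each node. Whether a cluster can be smoothed is then a question about holomorphic functions on Riemann surfaces.

\subsection{Counting conditions}
By the residue theorem, a ghost of genus $\gamma$ imposes $\gamma$ linear conditions on each of the $n$ coordinates of the limit. The conditions are given by a limit of canonical linear systems, and such limits depend on fewer parameters than smooth curves do. This gains one complex dimension for an interior cluster, and one real dimension for a boundary cluster. A first order residue obstruction was found by Rezaee and Swaminathan \cite{RS}, and varieties of limit canonical systems were studied by Esteves and Medeiros \cite{EM}.

\subsection{Walls}
A projective curve degenerates to the cone over its hyperplane section; this is Pinkham's sweeping out of the cone \cite{Pinkham}, see also \cite{Stevens}. If the hyperplane section determines the curve up to translation and dilation, the degeneration has codimension one. Apart from conics, no space curve has this property. We construct a real curve in $\P^4$ which does.

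\section{Curves, maps, and cores}

Throughout, the data may depend on a parameter $t\in T$, where $T$ is a point or $[0,1]$. Maps $u$ are then replaced by pairs $(u,t)$, and open subsets of $X$ by open subsets of $X\times T$. We suppress $t$. If $L=\emptyset$, then $\omega$ may depend on $t$ too. The class $d$ is fixed.

\subsection{Almost complex structures}\label{ssec:J}
Structures that are standard near $L$ exist, and any two are joined by a path along which the holomorphic charts vary smoothly. Indeed, let $L_\C$ be the complexification of a real analytic structure on $L$. Any two real analytic structures differ by a diffeomorphism close to the identity. So the standard germs are the push-forwards of the structure of $L_\C$ by germs of diffeomorphisms $(L_\C,L)\to(X,L)$ whose restriction to $L$ is isotopic to the identity. With this restriction fixed, the 1-jets along $L$ that give tame germs correspond to the tame complex structures on $TX|_L$, a contractible space. Germs with a given 1-jet form a convex set in tubular coordinates. Finally, tame germs extend over $X$, also in families.

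For a small $J$-antilinear endomorphism $Y$ of $TX$, put $J_Y=(1+Y)J(1+Y)^{-1}$. We call $Y$ a \emph{tensor}. A map is $J_Y$-holomorphic if and only if $\dbar_Ju=Y\circ\partial_Ju$. Fix $\epsilon_0>0$, depending continuously on $J$, such that $J_Y$ is tame whenever $\|Y\|_{C^0}\le\epsilon_0$. Fix a closed Weinstein neighborhood $N_*$ of $L$, and an open neighborhood $N\subset N_*$ of $L$ such that $J$ is integrable near $\overline N$.

\subsection{Cores}
As in \cite{Liu,ES}, domains may have interior nodes, hyperbolic boundary nodes, and elliptic boundary nodes (collapsed boundary circles). We also allow a finite unordered set of interior marked points. Maps are of class $H^3$ on each irreducible component, and each component is constant or has positive area. The maps in Theorem \ref{thm:main} have no marked points. The \emph{complexity} of a stable map is its number of marked points minus $\chi$.

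\begin{definition}
The \emph{core} of a stable map $u$ is $\core(u)=(\tilde u,\tilde S,P)$, where $P\subset\tilde S$ consists of those nodal and marked points which do not map to $L$. A \emph{stratum} is the space of all cores with a given topological type of $(\tilde S,P)$.
\end{definition}

A core is itself a stable map with marked points $P$. Complexity is a sum over the normalized irreducible components: each contributes minus its Euler characteristic, plus $1$ for each interior special point, plus $\frac12$ for each boundary special point. By stability, ghosts contribute positively. So passing to the core does not increase complexity, and it decreases complexity if there is a ghost or a special point over $L$.

A stratum has the usual charts: one stabilizes the domain by points constrained to local hypersurfaces, and lets the map and the moduli of the domain vary. The chart transitions are sc-smooth, and there are sc-smooth partitions of unity \cite{HWZ}. By a \emph{smooth} function on a stratum we mean an sc-smooth one. In a chart, such a function is of class $C^k$ on the Hilbert manifold of $H^{3+k}$ maps, so the ordinary implicit function theorem applies to it.

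\subsection{Compact sets of maps}
A \emph{box} is a closed coordinate ball $Q\subset X\setminus N_*$ together with an integer $m\ge1$. We write $\frac12Q$ for the concentric ball of half the radius. Given finitely many boxes $(Q_\alpha,m_\alpha)$, consider tuples of smooth tensors $Y_0$ and $Y_{\alpha,l}$, $1\le l\le m_\alpha$, such that $Y_0$ vanishes on $N$, $Y_{\alpha,l}$ is supported in $\frac12Q_\alpha$, and
\begin{equation}\label{eq:small}
\|Y_0\|_{C^0}+\sum_\alpha\max_l\|Y_{\alpha,l}\|_{C^0}<\epsilon_0 .
\end{equation}
A \emph{labeling} of $u$ is a choice of locally constant functions $\ell_\alpha\colon u^{-1}(\operatorname{int}Q_\alpha)\to\{1,\dots,m_\alpha\}$. A tuple and a labeling determine the equation
\begin{equation}\label{eq:sheet}
\dbar_Ju=\Bigl(Y_0+\sum_\alpha Y_{\alpha,\ell_\alpha}\Bigr)\circ\partial_Ju .
\end{equation}

\begin{definition}
The \emph{pool of level $c$} of a $C^\infty$-compact set of tuples is the set $K$ of stable maps of class $d$ and complexity at most $c$ which solve \eqref{eq:sheet} for one of these tuples and some labeling. We give $K$ the usual, metrizable, Gromov topology. We write $\bar K=\core(K)$ and give it the quotient topology.
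\end{definition}

\begin{lemma}\label{lem:pool}
A pool is compact, and convergence in it is $C^\infty$ away from the nodes of the limit. The topological types of its elements, and in particular the numbers $|P|$, lie in a finite set depending only on $J$, $d$ and $c$.
\end{lemma}

\begin{proof}
A solution of \eqref{eq:sheet} has energy density bounded by a fixed multiple of $u^*\omega$. Hence any closed 2-form vanishing on $L$ has bounded periods over its components. The nonconstant components therefore represent finitely many classes in $H_2(X,L;\R)$, and their areas are bounded below. This bounds their number. Together with the bound on complexity, this proves the last assertion.

We use the compactness theorem of Ivashkovich and Shevchishin \cite[Theorem 1.1 and \S5]{IS}. It concerns stable maps of fixed topological type and bounded area, with image in a compact set and boundary on a totally real submanifold, which are holomorphic for a uniformly convergent sequence of \emph{continuous} almost complex structures. It gives a Gromov convergent subsequence, converging in $W^{1,p}$ away from the nodes for all $p<\infty$.

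Let $h$ be the number of boxes. Choose smooth functions $\varphi_\alpha\ge0$ which are positive exactly on $\operatorname{int}Q_\alpha$, and lift a labeled solution to
\[
\hat u=\bigl(u,(\ell_\alpha\cdot\varphi_\alpha\circ u)_\alpha\bigr)\colon (S,\partial S)\to (X\times\C^h,L\times\R^h).
\]
The lift lies in the union $\hat X$ of the finitely many graphs of the maps $(l_\alpha\varphi_\alpha)_\alpha$. Give such a graph the almost complex structure with tensor $Y_0+\sum Y_{\alpha,l_\alpha}$. Where two graphs meet, they have the same tangent space and the same structure, since $d\varphi_\alpha$ and $Y_{\alpha,l}$ vanish wherever $\varphi_\alpha$ does. Together with the structure of $\C^h$ we get a continuous almost complex structure along $\hat X$. It extends to a neighborhood, continuously in the tuple. So any sequence of lifts has a convergent subsequence. The projection $\hat X\to X$ has finite fibers, so the limit projects to a stable map, and this map is a labeled solution of \eqref{eq:sheet}.

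On a small connected neighborhood of a point of the limit other than a node, all labels that enter \eqref{eq:sheet} are constant. There the maps are holomorphic for a compact family of smooth structures, and elliptic regularity gives $C^\infty$ convergence.
\end{proof}

Order the strata by increasing complexity, and for equal complexity by decreasing $|P|$, breaking ties arbitrarily.

\begin{lemma}\label{lem:cores}
The space $\bar K$ is compact and metrizable. The union of an initial segment of strata is closed in $\bar K$. On each stratum, $\bar K$ induces the $C^\infty$ topology.
\end{lemma}

\begin{proof}
Cores of elements of $K$ lie in $K$. Suppose that $u_k\to u$ and $\core(u_k)\to u'$ in $K$. We claim that $\core(u)=\core(u')$. Pass to a subsequence of constant topological type, with the same special points over $L$. Normalizing the nodes of the $u_k$, marking their preimages, and discarding the ghosts of the $u_k$ commutes with the limit. It changes neither the nonconstant components of $u$ nor their special points. Forgetting the marked points over $L$ also commutes with the limit, and changes the limit only over $L$. This proves the claim.

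By the claim and compactness of $K$, having the same core is a closed equivalence relation. This gives the first assertion. Now let cores in one stratum converge in $K$ to $u'$. If $u'$ is a core, it lies in the same stratum and the convergence is $C^\infty$. Otherwise $\core(u')$ has smaller complexity, or has the same complexity and larger $|P|$. The other assertions follow.
\end{proof}

A function from a closed subset of $\bar K$ to $[0,1]$ is \emph{regular} if it is continuous and, on each stratum, is locally the restriction of a smooth function to $[0,1]$.

\begin{lemma}\label{lem:tietze}
A regular function $f$ on a closed set $A\subset\bar K$ has a regular extension to $\bar K$. If $A$ is a union of strata of $\bar K$, the extension can be taken positive outside $A$.
\end{lemma}

\begin{proof}
We add the strata to $A$ one at a time, in order. Let $B$ be the next stratum of $\bar K$, and $B'\subset A$ the union of the earlier ones. By Tietze's theorem, $f$ has a continuous extension $g$ to $A\cup B$, positive outside $A$. Near a point of $A\cap B$, approximate $g$ by a local smooth extension of $f$. Near a point of $B\setminus A$, approximate it by a positive constant on a neighborhood disjoint from $A$. A smooth partition of unity patches these to a function on $B$ which equals $f$ on $A\cap B$ and differs from $g$ by at most the distance to $B'$. Together with $f$, it is continuous on each of the closed sets $A$ and $B\cup B'$.
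\end{proof}

In particular, disjoint closed subsets of $\bar K$ are separated by regular functions.

\section{Basic perturbations}

\subsection{Flatteners and boxes}
Embed $X$ in a Euclidean space, and let $\Pi$ be the nearest point projection from a tubular neighborhood. Choose charts $\phi_x$, from a ball of fixed radius around $x$ to $T_xX$, depending smoothly on $x\in X$, with $\phi_x(x)=0$ and $d\phi_x(x)=\id$. We require $\phi_x$ to be holomorphic for $x$ in an open set $N'\supset\overline N$. These conditions are convex, so such charts are given by a partition of unity in $x$. We call $J$, $N$, the embedding and the charts the \emph{background}. By Section \ref{ssec:J} and convexity, any two backgrounds are joined by a path, along which $N$ and the radius may shrink.

For a smooth map $\rho\colon X\to X$ which is $C^0$-close to the identity and satisfies $\rho(\overline N)\subset N'$, put
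\[
J^\rho(x)=\bigl(\phi_{\rho(x)}^*J(\rho(x))\bigr)(x),\qquad J^\rho=J_{Y^\rho}.
\]
Then $Y^\rho$ vanishes on $N$, and tends to zero uniformly as $\rho$ tends to the identity. The structure $J^\rho$ is integrable wherever $\rho$ is locally constant.

A \emph{flattener} is a smooth map $\theta\colon X\to X$, together with an open set $O\supset L$, such that $\theta$ is constant near each point of $O\setminus N$. Let $U(O)$ be the set of cores with $\tilde u(P)\subset O$. For a box $(Q,m)$, let $U(Q)$ be the set of cores such that $\tilde u(P)\cap Q=\emptyset$, the map $\tilde u$ is transverse to $\partial Q$, and $\tilde u^{-1}(Q)$ consists of $m$ discs, each of which is embedded by $\tilde u$ and meets the interior of $\frac12Q$.

The sets $U(O)$ and $U(Q)$ are open in every stratum and in every $\bar K$. Indeed, if $u_k\to u$, then the images of the special points of $u_k$ accumulate only on $\tilde u(P)\cup L$, and over the complement of this set the convergence is smooth.

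\subsection{The multi-section}
\begin{definition}\label{def:pert}
A \emph{perturbation of level $c$} consists of the following data.
\begin{enumerate}
\item Finitely many flatteners $(\theta_i,O_i)$, including $(\id,N)$, such that the $U(O_i)$ cover the cores of every pool of level $c$.
\item Finitely many boxes $Q_\alpha$, with tensors $Y_{\alpha,l}$.
\end{enumerate}
Let $\Delta$ be the polytope of all $y=(y_i,\beta_\alpha)$ with entries in $[0,1]$ and $\sum y_i=1$. Put $\rho_y=\Pi(\sum y_i\theta_i)$. We require that the tuple $(Y^{\rho_y},\beta_\alpha Y_{\alpha,l})$ be defined and satisfy \eqref{eq:small} for every $y\in\Delta$. Let $K$ be the pool of level $c$ of these tuples.
\begin{enumerate}
\setcounter{enumi}{2}
\item A \emph{coefficient map} $y\colon\bar K\to\Delta$ with regular entries, such that $y_i$ is supported in $U(O_i)$ and $\beta_\alpha$ is supported in $U(Q_\alpha)$.
\end{enumerate}
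\end{definition}

By a partition of unity, extend $y$ to a smooth map from each stratum to $\Delta$, keeping $\beta_\alpha$ supported in $U(Q_\alpha)$. Let $u$ be a stable map with core $v$. A \emph{branch} at $u$ is a choice, for each $\alpha$ with $v\in U(Q_\alpha)$, of a \emph{bijection} $\ell_\alpha$ from the discs over $Q_\alpha$ to $\{1,\dots,m_\alpha\}$. We give the branches equal weights with sum one, and set
\begin{equation}\label{eq:lambda}
\lambda(u)=\Bigl(Y^{\rho_{y(v)}}+\sum_\alpha\beta_\alpha(v)\,Y_{\alpha,\ell_\alpha}\Bigr)\circ\partial_Ju .
\end{equation}
Since $\beta_\alpha$ vanishes near every core outside $U(Q_\alpha)$, this is locally a finite weighted family of sections. It vanishes on ghosts and over $N$. A stable map solves a branch of $\dbar_Ju=\lambda(u)$ if and only if its core does. Every solution of complexity at most $c$ lies in $K$, so the solutions do not depend on the extension of $y$.

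\begin{lemma}\label{lem:basic}
A perturbation has the following properties.
\begin{enumerate}
\item The solutions form a closed subset of $K$.
\item Let $v=(\tilde u,\tilde S,P)\in\bar K$ and $x\in\tilde u(P)\cup N$. There are a neighborhood $V$ of $x$ and charts $\psi_y\colon V\to\C^n$, depending smoothly on $y$, such that every solution $u'$ with core $v'$ near $v$ is holomorphic over $V$ in the chart $\psi_{y(v')}$. If $x\in L$, the charts take $L$ to $\R^n$.
\item Whether a core is a transverse solution in its stratum depends only on the restriction of $y$ to $\bar K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let solutions $u_k$ converge to $u$. Their coefficients converge. If $\core(u)\notin U(Q_\alpha)$, then $\beta_\alpha$ eventually vanishes along the sequence. Otherwise the discs over $Q_\alpha$ converge, and so do their labels along a subsequence.

(2) This is clear for $x\in N$. Otherwise $x\in\tilde u(P)$. Near $v$, the coefficient $\beta_\alpha$ vanishes if $x\in Q_\alpha$, and $y_i$ vanishes if $x\notin O_i$. The remaining $\theta_i$ are constant near $x$. So we may take $\psi_y$ to be $\phi_{\rho_y(x)}$, followed by a smoothly varying complex linear isomorphism.

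(3) Let $F$ be the open face of $\Delta$ containing $y(v)$. The differential at $v$ of any smooth extension of $y$ takes values in $TF$. Let $\hat D(\xi,\dot y)$ be the linearization of the equation in which $y\in F$ is a free variable. The actual linearization is $\xi\mapsto\hat D(\xi,dy(\xi))$. It is onto if and only if $\hat D$ is onto and $\dot y-dy(\xi)$ maps $\ker\hat D$ onto $TF$. If $\hat D$ is onto, its kernel is tangent to a manifold of solutions with $y$ free. These lie in the pool, so the restriction of $y$ to $\bar K$ determines $dy$ on $\ker\hat D$.
\end{proof}

\section{Ghost bubble censorship}

\subsection{Smoothable germs}
Let $r\ge1$ and $\gamma\ge0$, and assume that $\delta=\gamma+r-1$ is positive. Let $F$ be a nodal curve obtained by attaching $r$ discs at their centers to a connected stable $r$-pointed curve $G$ of genus $\gamma$. When $(\gamma,r)=(0,2)$, we let $G$ be a point, so that $F$ is an ordinary node.

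\begin{definition}
A tuple $f=(f_1,\dots,f_r)$ of holomorphic germs $(\C,0)\to\C^n$ is \emph{$\gamma$-smoothable} if, for some such $F$, the map which is $f_i$ on the $i$th disc and constant on $G$ is a Gromov limit of holomorphic maps $f^k\colon F_k\to\C^n$. Here the $F_k$ are smooth or nodal, and each of their irreducible components meets the boundary.
\end{definition}

This notion does not depend on holomorphic coordinates in the source or the target.

\begin{proposition}\label{prop:censor}
Put $p=2\gamma-2+2r$. The $p$-jets of $\gamma$-smoothable tuples lie in an algebraic subset $W$ of the space of jets, of complex codimension at least
\[
(n-3)\delta+r+1 .
\]
If $n=3$ and $(\gamma,r)\ne(0,2)$, the codimension can be taken to be at least $r+2$.
\end{proposition}

\begin{proof}
The equalities $f_1(0)=\dots=f_r(0)$ are $n(r-1)$ conditions. If $\gamma=0$, then $r\ge2$, and these suffice for the first assertion. Assume $\gamma\ge1$.

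\emph{Limit canonical systems.}
Call the marked points of a curve in $\Mbar_{\gamma,2r}$ $\infty_i$ and $1_i$, for $1\le i\le r$. Let $\mathcal D\subset\Mbar_{\gamma,2r}$ be the closed locus of curves obtained by attaching $r$ copies of $\P^1$ to some $G$. The $i$th copy has a coordinate $z$, is attached at $z=0$, and carries $\infty_i$ and $1_i$ at $z=\infty$ and $z=1$.

Let $\mathcal J$ be the vector bundle on $\Mbar_{\gamma,2r}$ whose fiber is the sum, over $i$, of the germs of differentials at $\infty_i$ modulo those vanishing to order $p-1$. Over $\mathcal D$ it is canonically trivial, with fiber
\[
\mathcal P=\Bigl(\operatorname{span}\{z^{-m}dz : 2\le m\le p\}\Bigr)^{\oplus r}.
\]
The Hodge bundle maps to $\mathcal J$. The map is injective at any curve all of whose components contain some $\infty_i$, because the dualizing sheaf has degree at most $2\gamma-2<p-1$ on each component. On the dense open set where it is injective, it defines a section of the Grassmann bundle $\operatorname{Gr}(\gamma,\mathcal J)$. The closure of this section is irreducible of dimension $3\gamma-3+2r$, and its part over $\mathcal D$ is a proper closed subset. That part therefore projects onto a closed subvariety
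\[
\mathcal G\subset\operatorname{Gr}(\gamma,\mathcal P),\qquad\dim\mathcal G\le3\gamma-4+2r .
\]

We claim that for every $\gamma$-smoothable $f$ there is $\Omega\in\mathcal G$ with
\begin{equation}\label{eq:residue}
\sum_{i=1}^r\operatorname{Res}_{z=0}f_i\,\eta_i=0\qquad\text{for all }(\eta_1,\dots,\eta_r)\in\Omega .
\end{equation}
For fixed $\Omega$, these are $n\gamma$ independent linear conditions on the nonconstant terms of the $p$-jet. So the claim gives an algebraic set $W$ of codimension at least
\[
n(r-1)+n\gamma-(3\gamma-4+2r)=(n-3)\delta+r+1 .
\]

\emph{Proof of the claim.}
Near a small circle $|z|=\rho$ in each disc, choose holomorphic coordinates on $F_k$ converging to $z$. Cut along the circles of radius $\rho$ in these coordinates, and cap off with copies of $\{\rho\le|z|\le\infty\}$. This gives curves $C_k\in\Mbar_{\gamma,2r}$ converging to some $C\in\mathcal D$. Every component of $C_k$ contains some $\infty_i$. Along a subsequence, the images of $H^0(C_k,\omega_{C_k})$ in $\mathcal J$ converge to some $\Omega\in\mathcal G$.

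Fix $(\eta_i)\in\Omega$, and differentials $\eta^k$ on $C_k$ whose jets converge to it. We show that a subsequence of $\eta^k$ converges to $\eta_i$ on compact subsets of the $i$th copy of $\P^1\setminus\{0\}$. The sheaf $\omega_C(2\sum\infty_i)$ has no first cohomology. So its section which is $dz$ on each $\P^1$ and zero on $G$ is a limit of sections $\zeta^k$ on the curves $C_k$. On each component of $C_k$, the meromorphic function $\varphi^k=\eta^k/\zeta^k$ is constant or takes each value at most $p$ times.

Put $w=1/z$ and fix $R>1$. Trivialize the universal curve near the disc $|w|\le R$ in the $i$th copy of $\P^1$, with $\infty_i$ at $w=0$. For large $k$, the function $\varphi^k=\sum_{m\ge2}a_m^kw^m$ is holomorphic on this disc, and the $a_m^k$ with $m\le p$ converge to the coefficients of $\eta_i/dz$. Cartwright's theorem \cite[Chapter 2]{Hayman} states that a $p$-valent function $\sum a_mw^m$ on the unit disc is bounded on $|w|\le\frac12$ by $A_p\max_{m\le p}|a_m|$, where $A_p$ depends only on $p$. Thus
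\[
\max_{|w|\le R/2}|\varphi^k|\le A_pR^p\max_{m\le p}|a_m^k| .
\]
As $R$ is arbitrary, a subsequence converges to an entire function of growth $O(|w|^p)$. This is a polynomial of degree at most $p$, so it is $\eta_i/dz$.

The residue theorem on $F_k$ gives $\sum_i\oint_{|z|=\rho}f^k\eta^k=0$, since the residues at any nodes cancel. In the limit we obtain \eqref{eq:residue}.

\emph{The case $n=3$.}
If $r\ge3$, then $3(r-1)\ge r+2$. If $r\le2$ and $\gamma\ge1$, it suffices to show that the vectors $f_i'(0)$ are linearly dependent. This is known \cite{SOB,DW}, and here it is elementary. Suppose they are independent, and choose a linear function $x$ which is nonzero on each of them. After shrinking, $x\circ f^k$ presents $F_k$ as a branched cover of degree $r$ of a disc. If $r=1$, then $F_k$ is a disc. If $r=2$, choose a linear function $x'$ with different slopes $dx'/dx$ on the two branches. The square of the difference of the two values of $x'\circ f^k$ is a holomorphic function on the disc, with two zeros for large $k$. It vanishes under each branch point, and to order at least two under each node. So a smoothing of $F_k$ has Euler characteristic at least $0$. In both cases $\gamma=0$, a contradiction.
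\end{proof}

\subsection{Clusters}\label{ssec:clusters}
Let $u$ be a limit of bare solutions for some perturbation, and consider a cluster of $u$ mapping to $x$. By Lemma \ref{lem:basic}(2), near the cluster the whole sequence is holomorphic in a convergent sequence of charts around $x$. A compact component on which a map to $\C^n$ is holomorphic is a ghost. So for an interior cluster, the germs of $\tilde u$ at the attaching points form a $\gamma$-smoothable tuple, where $\gamma$ is the genus of the cluster. For a boundary cluster the same holds after doubling by Schwarz reflection, and we let $r$, $\gamma$ and $\delta$ refer to the double. The double is connected. It has one disc for each boundary attaching point, and two for each interior one.

We refer to these as \emph{interior} and \emph{boundary smoothable germs}. In the boundary case, the jets at the attaching points make up a real form of the jet space of the double. The intersection of $W$ with a real form has real dimension at most $\dim_\C W$. So the jets of smoothable germs lie in a real algebraic set of real codimension at least
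\begin{equation}\label{eq:kappa}
\kappa=\begin{cases}
2\bigl((n-3)\delta+r+1\bigr)&\text{for an interior germ,}\\
(n-3)\delta+r+1&\text{for a boundary germ.}
\end{cases}
\end{equation}
For a boundary germ with $n=3$ and $(\gamma,r)\ne(0,2)$, we take $\kappa=r+2$ instead.

\section{Transversality and genericity}

A \emph{marked solution} is a core which solves a branch, together with finitely many further distinct points of $\tilde S\setminus P$, in the interior or on the boundary. Its \emph{points} are these and the elements of $P$. Let $k_{\rm in}$ and $k_{\rm bd}$ be the numbers of its interior and boundary points.

\begin{definition}\label{def:generic}
A perturbation is \emph{generic} if the following hold for every stratum, every branch, and any number of further points.
\begin{enumerate}
\item[(G1)] The marked solutions are transversely cut out. So in each chart they form a manifold of dimension $\ind(d,\chi(\tilde S))+\dim T+2k_{\rm in}+k_{\rm bd}$.
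\item[(G2)] Evaluation at the points is transverse to each submanifold of $X^{k_{\rm in}}\times L^{k_{\rm bd}}$ defined by requiring some entries to coincide and some to lie on $L$. The condition that $du$ vanish at a given point is also transverse.
\item[(G3)] Prescribe disjoint sets of points, and for each a genus and whether it is to be an interior or a boundary germ. The marked solutions which have smoothable germs of these kinds there, over points of $\tilde u(P)\cup L$, lie in countably many submanifolds of codimension at least $\sum\kappa$.
\end{enumerate}
If $T=[0,1]$, we require the same over each endpoint.
\end{definition}

The following form of jet transversality is standard; compare \cite[Section 6]{CM}.

\begin{lemma}\label{lem:jets}
Let $D$ be a real linear Cauchy--Riemann operator with smooth coefficients and totally real boundary condition on a compact surface. Let $z_1,\dots,z_k$ be distinct points, with local coordinates $s+it$ and trivializations that are real along the boundary. Let $\mathcal V$ be a space of smooth $(0,1)$-forms whose closure contains all forms compactly supported in some open subset $\Omega$ of the interior which meets every component. Then, for any $p$ and all large $l$, the map
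\[
(\xi,\nu)\mapsto\bigl(D\xi+\nu,\ (\partial_s^m\xi(z_i))_{m\le p,\,i\le k}\bigr)
\]
is onto on $H^l\times\mathcal V$. At boundary points the derivatives are understood to take real values.
\end{lemma}

\begin{proof}
The restriction to $\nu=0$ is Fredholm. So we may assume that $\mathcal V$ consists of all forms compactly supported in $\Omega$, and that $\overline\Omega$ misses the $z_i$. An element of the kernel of $D^*$ orthogonal to $\mathcal V$ vanishes on $\Omega$, hence everywhere, by the Carleman similarity principle. Thus $D\xi+\nu$ is onto. The same argument works on $W^{1,q}$, $q>2$, when the zeroth order term is only bounded.

Given the derivatives, use them as Cauchy data on $t=0$ and solve $D\xi_0=0$ formally at each $z_i$. This gives a smooth section $\xi_0$, satisfying the boundary condition, such that $D\xi_0$ vanishes to infinite order at the $z_i$. Let $\sigma$ be the canonical section of the line bundle $\cO((p+1)\sum z_i)$, taken real along the boundary. Then $\sigma^{-1}D\sigma$ is a Cauchy--Riemann operator with bounded zeroth order term, and $\sigma^{-1}D\xi_0$ is smooth. So there is a bounded $\xi_1$ with $D(\xi_0+\sigma\xi_1)\in\mathcal V$. The section $\xi_0+\sigma\xi_1$ is smooth, by elliptic regularity, and has the same $p$-jets as $\xi_0$.
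\end{proof}

Let $\cA$ be one of the following: the empty set; the cores of complexity less than $c$, with $T$ a point; or the cores over $\partial T$, with $T=[0,1]$ and the background constant near the endpoints. In the second case, a perturbation over $\cA$ means one of level $c-1$. An \emph{extension} of a perturbation $\lambda$ over $\cA$ is a perturbation whose flatteners, boxes and tensors include those of $\lambda$, whose coefficients agree with those of $\lambda$ on the pool of $\lambda$, and whose new coefficients vanish on $\cA$.

A solution of an extension that lies over $\cA$ belongs to the pool of $\lambda$. So over $\cA$ an extension has the same solutions as $\lambda$, with the same weights. By Lemma \ref{lem:basic}(3), it is generic there if $\lambda$ is.

\begin{proposition}\label{prop:extend}
Every generic perturbation over $\cA$ has a generic extension of level $c$ over $T$.
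\end{proposition}

\begin{proof}
\emph{Step 1: flatteners.}
If $T=[0,1]$, first continue the data at each endpoint as constant for a short time. Then end the open sets $O_i$, except for $N$, and deform the $\theta_i$ to the identity and the tensors to zero.

Any finite subset of $X$ lies in the open set of a flattener arbitrarily close to the identity: contract small disjoint balls. By Lemma \ref{lem:pool}, $|P|$ is bounded on all pools of level $c$. By compactness of the powers of $X$, we can therefore add finitely many flatteners so that Definition \ref{def:pert}(1) holds. Since the identity was already a flattener, \eqref{eq:small} still holds if the new ones are close enough to it.

Let $K^0$ be the resulting pool of level $c$. Extend the old coefficients to $\bar K^0$ by Lemma \ref{lem:tietze}, cutting them off so as to keep the support conditions, and set the new ones to zero. The sets $U(O_i)$ for old $i$, and $U(O_i)\setminus\cA$ for new $i$, are an open cover of $\bar K^0$. Choose regular functions $\chi_i$ supported in them, with $\sum\chi_i>0$. Choose a regular function $h$ which is $0$ on the old pool and $1$ where $\sum y_i\le\frac12$. Replace $y_i$ by $y_i+h\chi_i$, and divide by the sum. This gives an extension $\lambda^0$. Let $M\subset\bar K^0$ be the compact set of cores solving it.

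\emph{Step 2: boxes.}
Consider a component of some $v\in M$. It has positive area, so it leaves $N_*$, where $\omega$ has a primitive vanishing on $L$. The map is locally holomorphic for smooth almost complex structures. So over $X\setminus N_*$ it has finite fibers and finitely many critical points \cite[Lemma 2.4.1]{MS}. Hence a small ball around a general point of the image of the component is a box $Q$ such that $v\in U(Q)$ and the component contains one of the discs.

Choose such a box for each component of $v$. Every component of a core near $v$ then contains a disc of one of these boxes, since the limit of a sequence of components contains a component of $v$. By compactness, there are finitely many new boxes $Q_\alpha$ and compact sets $M_\alpha\subset M\cap U(Q_\alpha)$ such that each component of each $v\in M$ contains a disc of some $Q_\alpha$ with $v\in M_\alpha$.

Let $\mathcal Y$ be a separable Banach space of tuples $\mathbf Y=(Y_{\alpha,l})$ for the new boxes, of Floer's $C_\varepsilon$ type. We take it dense in the smooth tuples, and its bounded sets are precompact in $C^\infty$. Let $K$ be the pool obtained by letting $\mathbf Y$ range over the $C^\infty$-closure of a small ball. Extend the coefficients of $\lambda^0$ to $\bar K$ as in Step 1. For the new boxes choose regular functions $\beta'_\alpha$, equal to $1$ on $M_\alpha$ and supported in $U(Q_\alpha)$. Choose a regular function $e$ with zero set $\cA\cap\bar K$, using Lemma \ref{lem:tietze} or $e=t(1-t)$. Put $\beta_\alpha=e\beta'_\alpha$, and let $y\colon\bar K\to\Delta$ be the resulting coefficient map.

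Real vectors $s=(s_i,s_\alpha)$ act on $\Delta$ by
\[
y_i\mapsto\frac{y_i\exp s_i}{\sum_jy_j\exp s_j},\qquad
\beta_\alpha\mapsto\frac{\beta_\alpha\exp s_\alpha}{\beta_\alpha\exp s_\alpha+1-\beta_\alpha}.
\]
The orbits are the open faces. Let $\lambda_{\mathbf Y,s}$ be the perturbation with new tensors $\mathbf Y$ and coefficient map $v\mapsto(e(v)s)\cdot y(v)$. It is an extension of $\lambda$, and the cores solving $\lambda_{0,0}$ form the set $M$.

The cores each of whose components contains a disc of a new box with $\beta'_\alpha>0$ form an open neighborhood of $M$ in $\bar K$. Since $K$ is compact, the proof of Lemma \ref{lem:basic}(1) shows that this neighborhood contains all cores solving $\lambda_{\mathbf Y,s}$ when $(\mathbf Y,s)$ is small.

\emph{Step 3: general position.}
Consider a marked solution outside $\cA$, for small $(\mathbf Y,s)$. Vary the map by $\xi$ and the tensors by $\dot{\mathbf Y}$, keeping $t$, the domain and the points fixed. The resulting variation of the coefficients is tangent to the open face containing them. Since $e>0$, it can be cancelled by varying $s$. With the coefficients held fixed in this way, the linearized equation is $D\xi+\nu$, where $D$ is a Cauchy--Riemann operator and, up to a bundle isomorphism,
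\[
\nu=\sum_\alpha\beta_\alpha\,\dot Y_{\alpha,\ell_\alpha}\circ\partial_Ju .
\]
Each component contains an embedded disc with $\beta_\alpha>0$. Because $\ell_\alpha$ is a bijection, one of the tensors $\dot Y_{\alpha,l}$ acts on this disc alone, even if the map is multiply covered. So the forms $\nu$ satisfy the hypothesis of Lemma \ref{lem:jets}. We apply the lemma at the points of the marked solution and at the stabilizing points of the chart, where we prescribe $\xi=0$.

It follows that the marked solutions outside $\cA$, for all small $(\mathbf Y,s)$, form separable Banach manifolds of any given finite smoothness. It also follows that taking jets at the points is a submersion on them. This remains true for jets taken in the charts $\psi_y$ of Lemma \ref{lem:basic}(2), since our variations fix $y$ to first order.

Locally, the loci in (G2) are preimages of submanifolds under these submersions. The loci in (G3) lie in preimages of the real algebraic sets of Section \ref{ssec:clusters}, which are finite unions of submanifolds. Countably many such local descriptions suffice. By the Sard--Smale theorem, applied to the projections to the space of $(\mathbf Y,s)$, the perturbation $\lambda_{\mathbf Y,s}$ is generic for a residual set of small $(\mathbf Y,s)$.
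\end{proof}

\section{Main results}\label{sec:main}

\subsection{Perturbations for bare curves}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a background. For each $d$, start at any level and apply Proposition \ref{prop:extend} repeatedly. This gives generic perturbations $\lambda_c$, each extending the one before. On each stratum, let $\lambda$ be given by the first $\lambda_c$ defined there. Then $\lambda$ and $\lambda_c$ have the same solutions in complexity at most $c$. Linear interpolation between their coefficients does not move any solution, so in this range we may identify them.

Given two such constructions and $\chi_{\min}$, take $c\ge1-\chi_{\min}$ large enough that both $\lambda_c$ are defined. Join the backgrounds by a path, and apply Proposition \ref{prop:extend} with $T=[0,1]$. It remains to derive the assertions of the theorem for a generic perturbation of level $c$ over $T$, for types with $\chi\ge-c$.

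The vanishing properties and (3) are immediate from \eqref{eq:lambda}. Compactness follows from Lemmas \ref{lem:pool} and \ref{lem:basic}(1).

Transversality in (1) is (G1). By (G2), the existence of two distinct points with the same image is a condition of codimension $2n-4$, $2n-3$ or $n-2$, according as none, one or both lie on the boundary. These numbers are positive, and they add for disjoint pairs. So a solution has boundedly many disjoint pairs of this kind, and is injective outside a finite set. Likewise, an interior point on $L$ has codimension $n-2$, and a critical point has codimension at least $n-1$.

For (2), mark all the attaching points of the clusters of $u$ on its core. An interior cluster contributes $2\delta$ to $\chi(\tilde S)-\chi$, and $2r$ to $2k_{\rm in}+k_{\rm bd}$. A boundary cluster contributes $\delta$ and $r$. By (G1), the marked core lies in a manifold of dimension
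\[
\ind(d,\chi)+\dim T+\sum_{\rm interior}2\bigl((n-3)\delta+r\bigr)+\sum_{\rm boundary}\bigl((n-3)\delta+r\bigr).
\]
By Section \ref{ssec:clusters}, its germs at the clusters are smoothable. By (G3) and \eqref{eq:kappa}, it lies in a set of dimension at most $\ind+\dim T-2a-b$. If $n=3$, each boundary cluster other than a single node lowers this bound by one more. This proves (2).

Now let $\ind=0$. Suppose that $T$ is a point or that $L=\emptyset$. By (2), no limit of bare solutions has a cluster. So the bare solutions have smooth domains and form a closed, hence compact, set. By the codimensions above, they are all 0-generic. This proves (4), and the assertion about families when $L=\emptyset$.

Finally let $\ind=0$, $n=3$ and $T=[0,1]$. The index is then zero for every $\chi$. By (G2), a solution with smooth domain is 0-generic or has exactly one transverse crossing. By (2), a limit of bare solutions is bare, and has at most one node, which is a boundary node. So the bare locus is compact. By (3), the nodal bare solutions of Euler characteristic $\chi$ correspond to the crossings of Euler characteristic $\chi+1$. Hence they are transversely cut out, and isolated in their stratum. They form a closed subset of the bare locus, so they are finite in number. Since $c\ge1-\chi_{\min}$, so are the crossings with $\chi\ge\chi_{\min}$. Thus the family is 1-generic.

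If a bare curve is a solution, its nodes are boundary nodes. The same is true if its normalization is a solution, since the latter has no interior double points. The last assertion now follows from (3).
\end{proof}

We record that, counted algebraically, each nodal solution is the limit of one end of the family of smooth solutions. Here and in Section \ref{ssec:gluing}, $\vartheta$ is a smooth function of $|z|$ which equals $1$ for $|z|\le2$ and $0$ for $|z|\ge3$.

\begin{lemma}\label{lem:ends}
In a generic 1-parameter family with $n=3$ and $\ind=0$, let $u$ be a nodal bare solution of some branch. For each small $\epsilon>0$, the solutions of this branch near $u$ with gluing parameter $\epsilon$ form a compact set with local degree $\pm1$.
\end{lemma}

\begin{proof}
Suppose the node is hyperbolic. In a chart around $\tilde u$ with the two nodal points marked, choose coordinates $z_1,z_2$ at these points so that the half-discs $|z_i|\le3$ map into one standard chart in $N$. Nearby domains are obtained by gluing with $z_1z_2=-\epsilon$. On the neck, a solution $u'$ is uniquely of the form $f_0+f_1(z_1)+f_2(z_2)$, where $f_0\in\R^n$ and $f_1,f_2$ are real power series vanishing at $0$. Put $g_1(z)=f_2(-\epsilon/z)$ and $g_2(z)=f_1(-\epsilon/z)$. Then $v=u'-\sum\vartheta(z_i)g_i(z_i)$ extends over the nodal points, as $f_0+f_i$.

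For fixed coefficients $y$, this identifies the solutions near $u$ with the maps $v$ near $\tilde u$ which take the same value at the two points, satisfy $\dbar v=-g_i\,\dbar\vartheta$ on $|z_i|\le3$, and satisfy the original equation elsewhere. The $g_i$ are recovered from $v$ by Cauchy integrals, so this system is smooth in $\epsilon$.

Omit the coefficients that vanish near $u$, and let the others be free variables. The system is then transverse at $\epsilon=0$. Its solutions form a product $[0,\epsilon_1)\times B$, where $B$ is a ball whose dimension is the number of free variables. It remains to impose $y=y(\core u')$. The right side is continuous where $y\in\Delta$, and we extend it continuously with values in $\Delta$, using the smooth extension at $\epsilon=0$. There the equation has a single nondegenerate solution. The lemma follows from homotopy invariance of the degree.

For an elliptic node the argument is the same, with domain $|z|^2\ge\epsilon$ and $g(z)=\overline{f(\epsilon/\bar z)}$.
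\end{proof}

\subsection{Counts of closed curves}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
The linearized operators are compact perturbations of complex linear ones, so the spaces of smooth solutions are canonically oriented. Consider smooth solutions with $k$ points of the domain, which may coincide. Take $\alpha$ transverse to their evaluation maps. The solutions which are not embedded, and the maps $\tilde u$ for nodal limits $u$, lie in countably many families of dimension at most $\ind-2$. A generic $\alpha$ misses the $k$-point evaluation maps of all these families. Since $u$ and $\tilde u$ have the same image, the constrained smooth solutions form a compact, hence finite, set of embedded curves.

For a generic path of perturbations, over a path of symplectic forms, and a generic homotopy of $\alpha$, the same argument gives a compact oriented weighted branched 1-manifold. The weighted count of its boundary is zero \cite{CMS}.
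\end{proof}

\section{Ghost walls}

In this section we prove Theorem \ref{thm:wall}.

\subsection{A curve determined by its hyperplane section}
Write $\P^4=\C^4\sqcup H$. By a curve in $\P^4$ we mean an unramified map from a connected nodal curve, transverse to $H$. Its \emph{ends} are the points over $H$, and $\cN$ is its normal bundle. On a smooth curve,
\[
\cN(-1)=\C^4/\tau,
\]
where $\tau\subset\C^4$ is the line bundle of tangent directions. Sections of $\cN(-1)$ are the first order deformations that fix the images of the ends. Translations and dilation give five of them, unless the curve is a line. A smooth curve is \emph{admissible} if it is real, its real locus divides it into two halves, and all its ends are real.

\begin{proposition}\label{prop:curve}
There is an admissible curve $C$ in $\P^4$, of positive genus, with $H^1(\cN_C)=0$ and $h^0(\cN_C(-1))=5$.
\end{proposition}

We build $C$ from many small copies of one curve. The input is a theorem of Larson \cite[Theorem 1.6]{Larson}: a general Brill--Noether curve in $\P^4$ has $H^1(\cN(-1))=0$, unless its degree and genus are $(8,5)$, $(9,6)$ or $(10,7)$. Here Brill--Noether curves are those in the component of the space of stable maps which dominates the moduli of curves and has nondegenerate general member.

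\begin{lemma}\label{lem:block}
There is a nondegenerate embedded admissible curve $R$, of degree $32$ and genus $35$, which has no flexes and satisfies $H^1(\cN_R(-1))=0$. It has $h^0(\cN_R(-1))=30$.
\end{lemma}

\begin{proof}
Take eight copies of a real rational normal quartic with four real ends, and glue each to the next at six real points off $H$. This gives a stable map $f$ of degree $32$ and genus $35$. On each copy $f^*T\P^4=\cO(5)^{\oplus4}$, so $H^1(f^*T\P^4)=0$ by induction along the chain. Thus $f$ is a smooth point of the Brill--Noether component, and its nodes can be smoothed independently. The real deformations which smooth all nodes compatibly with chosen halves of the copies are dividing and have real ends. They are Zariski dense in the component, whose general member is embedded. So Larson's theorem applies to a general one.

For $p\in R$ there is a hyperplane section containing $4p$, so $H^1(\cN_R(-4p))=0$. The three conditions for a flex at $p$ are therefore independent, and a general deformation has no flex. The last assertion is Riemann--Roch.
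\end{proof}

An \emph{input} on $R$ is a triple $(p,v,\xi)$ with $p\in R\setminus H$, $v\in\C^4\setminus\tau_p$ and $\xi\in\C^4/\C v$. Given inputs at distinct points, a \emph{response} is a rational section $s$ of $\cN_R(-1)$, regular away from these points, which at each of them satisfies
\begin{equation}\label{eq:response}
s=\frac{tv}{z}+h,\qquad h(p)\equiv\xi\pmod{v,\tau_p}.
\end{equation}
Here $z$ is a local coordinate at $p$, $t\in\C$, and $h$ is regular. We call $(\xi_i)$ \emph{constant} if all $\xi_i$ are represented by one vector of $\C^4$. That vector is then a response.

\begin{lemma}\label{lem:response}
Let $R$ be as in Lemma \ref{lem:block}. The following hold for general $v_1,\dots,v_{32}$, and continue to hold after a small change of $R$ and the $v_i$.
\begin{enumerate}
\item For general points $p_1,\dots,p_{32}$, every $(\xi_i)$ has at most one response.
\item If $(\xi_i)$ is not constant, then for general points it has no response.
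\end{enumerate}
\end{lemma}

\begin{proof}
For $k$ inputs with all $\xi_i=0$, the responses are the sections of a vector bundle $\mathcal E_k$ of Euler characteristic $30-k$. We first show that $H^1(\mathcal E_k)=0$ for $k\le30$ and general $p_i,v_i$.

Suppose this holds for some $k<30$, with each $v_i$ outside the osculating plane at $p_i$. Let $s\ne0$ be a section of $\mathcal E_k$. Since $R$ has no flexes, the osculating planes define a subbundle $T_R^{\otimes2}(-1)$ of $\cN_R(-1)$, of negative degree. If $s$ lay in it, then $s$ would have no poles and would vanish. So at a general point $p$, the vectors $w(0)$, $w'(0)$ and $s(p)$ are independent, where $w(z)$ spans $\tau$. Complete them to a basis by a vector $v$.

As $H^1(\mathcal E_k)=0$, there is a rational section $\sigma=v/z+h$ of $\mathcal E_k$ whose only pole is at $p$. Put $v_a=v+aw(0)$. Modulo $\tau$ we have $w(0)\equiv-zw'(0)+O(z^2)$, so
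\[
\sigma=\frac{v_a}{z}+h+aw'(0)+O(z).
\]
For general $a$, the vectors $h(p)+aw'(0)$ and $s(p)$ span $\C^4/(v,\tau_p)$. So the two conditions \eqref{eq:response} for $(p,v_a)$ are independent on the span of $\sigma$ and $H^0(\mathcal E_k)$. Hence $h^0(\mathcal E_{k+1})=29-k$, which completes the induction.

We may thus assume that any three of the $v_i$ are independent, and that for any thirty of them, at general points, every $(\xi_i)$ has exactly one response. These are open conditions on $R$ and the $v_i$.

Fix general $p_1,p_3,\dots,p_{32}$, and let $p_2$ tend to $p_1$. Near $p_1$, write a response as
\[
s=\frac{t_1v_1}{z-z_1}+\frac{t_2v_2}{z-z_2}+h .
\]
The last thirty inputs determine $s$ from $t_1$, $t_2$ and $\xi$. So on a fixed neighborhood of $p_1$ we have $|h|\le A(|\xi|+|t_1|+|t_2|)$, with $A$ independent of $p_2$. The vectors $v_1,v_2$ are independent modulo $\tau_{p_1}$. The conditions at $p_1$ and $p_2$ therefore give
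\[
|t_1|+|t_2|\le A'|z_1-z_2|\,(|\xi|+|t_1|+|t_2|).
\]
If $\xi=0$ and $p_2$ is close to $p_1$, this forces $s=0$. This proves (1).

Suppose that a fixed $\xi$ has a response for general points. By the estimate, $h$ stays bounded as $p_2\to p_1$. Reading the two conditions modulo $v_1$, $v_2$ and $\tau$, and passing to the limit, we find that $\xi_1-\xi_2$ lies in the span of $v_1$, $v_2$ and $\tau_{p_1}$. This holds for general $p_1$, and $R$ is nondegenerate. So $\xi_1-\xi_2$ lies in the span of $v_1$ and $v_2$. The same applies to any pair of indices, so the affine lines $\xi_i+\C v_i$ meet pairwise. No three are coplanar, so they have a common point. Thus $\xi$ is constant, which proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
\emph{A network.}
Regard the ends of $R$ as a subset $\Gamma$ of an affine chart $\R^3$ of $H(\R)$. For large $k$, let $V_j=\Gamma\times\{j\}\subset\R^4$, for $0\le j<k$. We read the index modulo $k$, and write $x\to x'$ when $x\in V_j$ and $x'\in V_{j+1}$. For each vertex $x$ there is a real linear image $R_x$ of $R$ whose ends $q_{xx'}$ lie in the directions $x'-x$, for $x\to x'$. Since $H^1(\cN_R(-1))=0$, the curves $R_x$ can follow any small real motion of the vertices. We move one layer at a time, until any four vertices are affinely independent and Lemma \ref{lem:response} applies to every $R_{x'}$ with the vectors $x'-x$, for $x\to x'$.

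We will choose real points $p_{xx'}\in R_{x'}$, always so that Lemma \ref{lem:response}(1) holds. A \emph{state} is a collection of sections $s_x$ such that each $s_{x'}$ is a response to the inputs
\[
\bigl(p_{xx'},\ x'-x,\ s_x(q_{xx'})\bigr),\qquad x\to x' .
\]
The constant sections $s_x=ax+b$, for $a\in\C$ and $b\in\C^4$, form states. We claim that for suitable points there are no others.

Choose the points on the curves of $V_0$. Let $E_0$ be the space of collections $(s_x)_{x\in V_0}$ with at most simple poles at these points. Its dimension does not depend on $k$. Suppose the points have been chosen through $V_j$. Let $E_j\subset E_0$ consist of the elements that can be continued by responses through $V_j$; the continuation is unique. If some element of $E_j$ gives a nonconstant input at some vertex of $V_{j+1}$, then by Lemma \ref{lem:response}(2) we can choose the next points so that $E_{j+1}\ne E_j$, and we do so.

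This happens at most $\dim E_0$ times. So for $k>2\dim E_0+2$ there are two consecutive layers on which every state consists of constant sections $c_x$. Between these layers, $c_{x'}-c_x=a_{xx'}(x'-x)$ for some scalars $a_{xx'}$. The sides of a quadrilateral with affinely independent vertices satisfy only one linear relation. So all $a_{xx'}$ are equal, and $c_x=ax+b$ on these layers. By uniqueness of responses, this persists around the whole cycle. The claim follows.

\emph{A nodal curve.}
For small real $\epsilon$, we seek small real deformations of the curves $R_x$ and of the points $p_{xx'},q_{xx'}$ on them, such that
\[
q_{xx'}=[\,\epsilon:x'-x+\epsilon p_{xx'}\,]\in\P^4,\qquad x\to x' .
\]
These equations hold at $\epsilon=0$, and are transverse there because $H^1(\cN_{R_x}(-1))=0$. So they have transverse solutions for small $\epsilon$. For $\epsilon\ne0$, they say that the curves $x+\epsilon R_x$ and $x'+\epsilon R_{x'}$ meet at the chosen points. Gluing there gives a real nodal curve $C_\epsilon$ in $\P^4$. By transversality, the subsheaf of $\cN_{C_\epsilon}$ of deformations preserving the nodes has no first cohomology. Hence $H^1(\cN_{C_\epsilon})=0$, and the nodes can be smoothed independently; compare \cite{HH}.

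We compute $H^0(\cN_{C_\epsilon}(-1))$. Consider a node with branches $A(z)$ and $B(z')$, translated so that $A(0)=B(0)=0$. Differentiating the map $A(z)+B(z')$ on $zz'=\theta$ with respect to $\theta$, one finds that the sections of the normal bundle are the pairs
\[
\frac{\theta B'(0)}{z}+h,\qquad\frac{\theta A'(0)}{z'}+h',\qquad h(0)\equiv h'(0)\pmod{A'(0),B'(0)} .
\]
Let $z$ and $z'$ be coordinates on $R_x$ at $q_{xx'}$ and on $R_{x'}$ at $p_{xx'}$, converging as $\epsilon\to0$. Then $A'(0)=\epsilon^{-1}v^\epsilon$ and $B'(0)=\epsilon w^\epsilon$, where $v^\epsilon$ tends to a nonzero multiple of $x'-x$ and $w^\epsilon$ tends to a generator of $\tau$ at $p_{xx'}$. With $t=\theta/\epsilon$, the two polar parts are $\epsilon^2tw^\epsilon/z$ and $tv^\epsilon/z'$.

These linear conditions depend continuously on $\epsilon$. They are imposed on the numbers $t$ and on sections of the $\cN_{R_x}(-1)$ with simple poles, which form spaces of constant dimension. At $\epsilon=0$ they are the equations for a state. By semicontinuity, $h^0(\cN_{C_\epsilon}(-1))\le5$ for small $\epsilon\ne0$.

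Finally, smooth all nodes of $C_\epsilon$ by a small real deformation, compatibly with chosen halves of the $R_x$. The result is admissible, and has the required cohomology by semicontinuity.
\end{proof}

\subsection{Gluing in the ghost}\label{ssec:gluing}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
Let $C$ be as in Proposition \ref{prop:curve}, with genus $\gamma$ and $r$ ends. Put $\delta=\gamma+r-1$. Let $C_b$, $b\in B$, be the universal real deformation of $C$ with its ends marked, so that $\dim B=3\gamma-3+r$. Choose real local coordinates $w_i$ at the ends, analytic in $b$ and defined beyond $|w_i|\le1$, in which a chosen half of $C_b$ is $\operatorname{Im}w_i\le0$. Expand a real basis of holomorphic differentials, analytic in $b$, as $\sum_{m\ge1}c_{i,m}(b)w_i^{m-1}dw_i$, with $c_{i,m}(b)\in\R^\gamma$.

Let $\cH$ be the Banach space of $r$-tuples of real series $f_i=\sum_{m\ge1}a_{i,m}z^m$ with summable coefficients. Define
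\[
\Phi_{\epsilon,b}\colon\cH\to\R^\gamma,\qquad\Phi_{\epsilon,b}(f)=\sum_{i,m}\epsilon^{m-1}a_{i,m}\,c_{i,m}(b),
\]
and apply it to vector valued series one coordinate at a time. If $\Phi_{\epsilon,b}(f)=0$, then the residue conditions for the principal parts $f_i(\epsilon/w_i)$ hold. So there is a real holomorphic function $F$ on $C_b\setminus\bigcup\{|w_i|\le|\epsilon|\}$ with
\begin{equation}\label{eq:F}
F=f_i(\epsilon/w_i)+h_i(w_i)
\end{equation}
near the $i$th end, where $h_i$ is holomorphic on the unit disc. We normalize by $h_1(0)=0$. Then the $h_i$ depend smoothly on $(\epsilon,b,f)$. They are $O(\epsilon)$, and so is $F$ away from the ends.

\emph{The inner solutions.}
The principal parts of $C\to\P^4$ give a linear $f'\in\cH^4$ with $\Phi_{0,b_0}(f')=0$. At $\epsilon=0$, only $b$ and the vectors $a_{i,1}\in\R^4$ enter the equation. In these variables, the kernel of its linearization is the space of real sections of $\cN_C$ modulo translations. Since $H^1(\cN_C)=0$, this has dimension $5r-\gamma-3=\dim B+4r-4\gamma$. So the linearization is onto. Near this point, the triples $(\epsilon,b,f')$ with $\Phi_{\epsilon,b}(f')=0$ therefore form an analytic Banach manifold $\cZ$, on which $\epsilon$ is a submersion.

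Write $\cZ_0$ for the level $\epsilon=0$. The equality $h^0(\cN_C(-1))=5$, which persists at nearby points, gives the following.
\begin{itemize}
\item[$(*)$] If a tangent vector to $\cZ_0$ has $\dot a_{i,1}=\sigma_ia_{i,1}$ for all $i$, then $\dot b=0$ and all $\sigma_i$ are equal.
\end{itemize}

We now add the other $n-4$ coordinates. For $\epsilon\ne0$ the map $\Phi_{\epsilon,b}$ is onto. Divide the analytic map $\Lambda^\gamma\Phi_{\epsilon,b}$ on $\cZ$ by the highest possible power of $\epsilon$. Replace $\cZ$ by a neighborhood of a point of $\cZ_0$ at which the quotient is nonzero. Then the kernels of $\Phi_{\epsilon,b}$, for $\epsilon\ne0$, extend to a subbundle $\mathcal K\subset\cZ\times\cH$ of codimension $\gamma$. Let $\cZ^n$ be the total space of $\mathcal K^{\oplus(n-4)}\oplus\R^n$. Its points are tuples $(\epsilon,b,f,f_0)$ with $f\in\cH^n$, $\Phi_{\epsilon,b}(f)=0$ and $f_0\in\R^n$.

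By $(*)$, the map $(b,f,f_0)\mapsto(f_0+f_i)_i$ immerses the level $\cZ^n_0$ in $(\R^r\oplus\cH)^n$. Its codimension is
\begin{equation}\label{eq:codim}
n(r-1)+n\gamma-\dim B=(n-3)\delta+2r .
\end{equation}
Locally, the image expresses finitely many Taylor coefficients as functions of the others. So for large $M$ it contains a tuple of polynomials, each of degree exactly $M$, at which it is transverse to the space of tuples of polynomials of degree at most $M$. The equations are linear in $(f,f_0)$. Rescaling $\cZ^n$, we may therefore assume that these polynomials map $|z|\le3$ into $N$. On the upper half of $\P^1$ they define holomorphic discs $v_i^0$ in $(\C\P^n,\R\P^n)$. Let $d$ be their total class, and let $\chi=1-\gamma$.

\emph{Matching.}
For a point of $\cZ^n$, and $W^{1,q}$ discs $v_i$ near $v_i^0$, where $q>2$, consider the system
\begin{equation}\label{eq:match}
\dbar_Jv_i=-h_i(\epsilon/z)\,\dbar\vartheta,\qquad\operatorname{Tay}(v_i)=f_0+f_i .
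\end{equation}
Here $\operatorname{Tay}(v_i)$ is the series defined by the Cauchy integrals over $|z|=\frac32$ of the reflection of $v_i$. For a solution of the first equation it is the Taylor series of $v_i$.

The system is smooth in $\epsilon$. It is transverse at our solution with $\epsilon=0$ and $J$ standard. Indeed, the discs $v_i^0$ are regular because $T\C\P^n$ is globally generated, and their deformations include all real polynomials of degree at most $M$. So for every $J$ as in the theorem, the nearby solutions form a nonempty manifold on which $\epsilon$ is a submersion.

Take a solution with $\epsilon>0$. By \eqref{eq:F}, the maps $f_0+F$ on the half of $C_b$, and $v_i+\vartheta h_i(\epsilon/z)$ on $|z|\ge\frac12$, agree under $z=\epsilon/w_i$. They define a $J$-holomorphic map of type $(d,\chi)$ with smooth domain. As $\epsilon\to0$, these maps converge to the discs $v_i$, attached to a half of $C_b$ as a ghost. Every solution at $\epsilon=0$ arises in this way.

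Parameterized $r$-tuples of discs have dimension $rn+\mu(d)=\ind+(n-3)\delta+3r$. By \eqref{eq:codim}, the solutions at $\epsilon=0$ form a submanifold of dimension $\ind+r$. Suppose that the reparameterizations $(\tau_i+\sigma_iz+\pi_iz^2)\partial_z$ are tangent to it. The discs must keep a common value at $0$, and their tangents there are nonzero and not all parallel. So all $\tau_i$ vanish. By $(*)$, all $\sigma_i$ are equal. This leaves at most $r+1$ directions. So the projection to unparameterized maps has rank at least $\ind-1$, which proves the first assertion.

\emph{Perturbed curves.}
Take $J$ standard and all charts $\phi_x$ holomorphic, so that $J^\rho=J$. Begin the construction of Theorem \ref{thm:main} at a level $c\ge-\chi$. In Proposition \ref{prop:extend}, the parameters $(\mathbf Y,s)$ may be taken arbitrarily small after the boxes and the pool have been fixed. Fix a branch at the limit map built from the $v_i^0$, and pass to the face of $\Delta$ defined by the coefficients that vanish near this map.

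Supplement \eqref{eq:match} by prescribing the values of $\ind+r$ functions which are local coordinates on its solutions at $\epsilon=0$. We may take $\ind-1$ of them to depend only on the unparameterized discs. If $\mathbf Y$ is small, then for every constant value of $y$ the perturbed system has a unique nearby solution, depending continuously on $y$, $\epsilon$ and the prescribed values. The glued map lies in the pool. By Brouwer's theorem, some $y$ equals the coefficient of its own glued map.

So for all nearby prescribed values and all small $\epsilon>0$ there is a smooth solution of $\dbar_Ju=\lambda(u)$. Letting $\epsilon\to0$, we obtain limits with a ghost, on which $\ind-1$ smooth functions of $\tilde u$ take all values in an open set. By Sard's theorem, these maps $\tilde u$ do not lie in a set of dimension at most $\ind-2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CM} K. Cieliebak and K. Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. 5 (2007), 281--356.

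\bibitem{CMS} K. Cieliebak, I. Mundet i Riera and D. Salamon, \emph{Equivariant moduli problems, branched manifolds, and the Euler class}, Topology 42 (2003), 641--700.

\bibitem{CMMP} A. Cobos Rabano, E. Mann, C. Manolache and R. Picciotto, \emph{Desingularizations of sheaves and reduced invariants}, arXiv:2310.06727.

\bibitem{DW} A. Doan and T. Walpuski, \emph{Counting embedded curves in symplectic 6-manifolds}, Comment. Math. Helv. 98 (2023), 693--769.

\bibitem{SOB} T. Ekholm and V. Shende, \emph{Skeins on branes}, arXiv:1901.08027.

\bibitem{ghost} T. Ekholm and V. Shende, \emph{Ghost bubble censorship}, arXiv:2212.05835.

\bibitem{ES} T. Ekholm and V. Shende, \emph{Counting bare curves}, arXiv:2406.00890.

\bibitem{EM} E. Esteves and N. Medeiros, \emph{Limit canonical systems on curves with two components}, Invent. Math. 149 (2002), 267--338.

\bibitem{FO} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999), 933--1048.

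\bibitem{HH} R. Hartshorne and A. Hirschowitz, \emph{Smoothing algebraic space curves}, in Algebraic geometry, Sitges 1983, Lecture Notes in Math. 1124, Springer, 1985, 98--131.

\bibitem{Hayman} W. K. Hayman, \emph{Multivalent functions}, second edition, Cambridge University Press, 1994.

\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, \emph{Polyfold and Fredholm theory}, Springer, 2021.

\bibitem{Ionel} E.-N. Ionel, \emph{Genus 1 enumerative invariants in $\P^n$ with fixed $j$ invariant}, Duke Math. J. 94 (1998), 279--324.

\bibitem{IS} S. Ivashkovich and V. Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Internat. Math. Res. Notices (2000), 1167--1206. Numbering as in arXiv:math/9903047.

\bibitem{Larson} E. Larson, \emph{The generality of a section of a curve}, J. Lond. Math. Soc. 104 (2021); arXiv:1605.06185.

\bibitem{Liu} C.-C. M. Liu, \emph{Moduli of $J$-holomorphic curves with Lagrangian boundary conditions and open Gromov--Witten invariants for an $S^1$-equivariant pair}, arXiv:math/0210257.

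\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

\bibitem{Niu} J. Niu, \emph{Refined convergence for genus-two pseudo-holomorphic maps}, Ph.D. thesis, Stony Brook University, 2016.

\bibitem{Parker} B. Parker, \emph{Orientations for skein-valued curve counting}, arXiv:2610.41233.

\bibitem{Pinkham} H. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque 20 (1974).

\bibitem{RS} F. Rezaee and M. Swaminathan, \emph{An obstruction to smoothing stable maps}, arXiv:2407.01845.

\bibitem{Stevens} J. Stevens, \emph{Non-smoothable curve singularities}, arXiv:2504.00854.

\bibitem{Xu} G. Xu, \emph{Reduced Gromov--Witten invariants without ghost bubble censorship}, arXiv:2604.13209.

\bibitem{Zinger} A. Zinger, \emph{A sharp compactness theorem for genus-one pseudo-holomorphic maps}, Geom. Topol. 13 (2009), 2427--2522.

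\end{thebibliography}

\end{document}
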